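# Well-posedness for the motion of a liquid with a free surface and a moving shoreline

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A perfect liquid lying on a solid bed is governed by Euler's equations
$$\rho D_tv=-\nabla p-\rho\nabla\phi,\qquad D_t\rho+\rho\operatorname{div}v=0\quad\text{in }\mathcal D_t\subset\mathbb R^3,\qquad D_t=\partial_t+v\cdot\nabla. \tag{1.1}$$
The potential $\phi(t,x)$ is given and smooth, for instance gravity plus a tide. The bed is the zero set of a given smooth function $b(t,x)$, with $\nabla b\ne0$ there, and the liquid lies on the side $b>0$. The boundary of $\mathcal D_t$ consists of the wetted part $\mathcal B_t$ of the bed and the free surface $\mathcal S_t$. These meet along the *shoreline*, at a *contact angle* $\omega$ measured inside the liquid. There is no surface tension, so the boundary conditions are
$$D_t\text{ is tangent to }\textstyle\bigcup_t\{t\}\times\mathcal B_t\text{ and to }\bigcup_t\{t\}\times\mathcal S_t,\qquad p=0\text{ on }\mathcal S_t. \tag{1.2}$$

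Let $h=\int_0^pdp/\rho$ be the enthalpy and write $\log\rho=e(h)$. We assume that $e$ is smooth and that either $e'>0$ or $e\equiv0$. The first case is the compressible liquid of Lindblad [L1], and the second is the incompressible liquid. With $N$ the outer unit normal, we impose the Taylor sign condition up to and including the shoreline:
$$a=-\nabla_Nh\ge c_0>0\quad\text{on }\mathcal S_t. \tag{1.3}$$

Differentiating $b=0$ twice along a particle path on the shoreline gives
$$a\,|\nabla b|\cos\omega=\nabla b\cdot\nabla\phi-\big(b_{tt}+2v\cdot\nabla b_t+\nabla^2b(v,v)\big). \tag{1.4}$$
Under gravity, on a bed that faces upward and at moderate velocities, the right side is positive. Then (1.3) forces $\omega<\pi/2$. Acute angles are therefore the natural range for a beach, and we treat all of them.

When the free surface does not touch a solid, the local theory is well developed. For incompressible liquids see Wu [W1], Christodoulou–Lindblad [CL], Lindblad [L3] and Ifrim–Pineau–Tataru–Taylor [IPTT]. For compressible liquids, Lindblad solved the linearized problem in [L1] and the nonlinear one in [L2]. Later results include [T, CHS] and the Hadamard theory of Luo–Zhang [LZ].

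Much less is known when there is a shoreline. The closest work is by de Poyferré [dP], who proved *a priori* estimates for incompressible liquids with small contact angle. Vertical walls met at a right angle can be handled by reflection [ABZ]. Corners at which (1.3) degenerates are studied in two dimensions in [KW, W2]. With surface tension and dissipation at the contact points, Ming–Wang [MW] proved two-dimensional well-posedness for acute angles, and Huang–Li–Wang obtained a compressible counterpart (see the account in [LZ]). Lannes–Métivier [LMe] solved the shoreline problem for one-dimensional shallow water models. Lannes–Ming [LMi] treated linear waves in domains with corners. We know of no earlier existence theorem for (1.1)–(1.3) in three dimensions with a moving shoreline and a variable contact angle.

We use Lagrangian coordinates. Let $\Gamma\subset\mathbb R^2$ be a compact connected domain with smooth boundary. Let $r\in C^\infty(\Gamma)$ be positive inside and vanish simply on $\partial\Gamma$. The reference domain is
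$$\Omega=\{(y',y^3):y'\in\Gamma,\ 0\le y^3\le r(y')\},$$
with faces $B=\{y^3=0\}$ and $S=\{y^3=r\}$, and edge $L=B\cap S$. This fixes only the diffeomorphism type of $\mathcal D_0$; the surface may overturn. Put $z=y^3/r$. Near $L$ we use a coordinate $s$ along $\partial\Gamma$, together with either $(r,z)$ or
$$\eta^1=r-y^3,\qquad\eta^2=y^3 .$$

Solutions are not expected to be smooth at $L$, so we measure regularity with a finite family of vector fields $Z$. It consists of $\partial_t$, $\partial_z$, and generators of the smooth fields on $\Gamma$ tangent to $\partial\Gamma$, acting at fixed $z$. Near $L$ these amount to $\partial_t,\partial_s,r\partial_r,\partial_z$. Define spaces $\mathcal A^\mu$ by the norms
$$\|u\|_{\mathcal A^\mu,k}=\sum_{|\alpha|\le k}\sup_t\|r^{-\mu-1}Z^\alpha u\|_{L^2(\Omega)}. \tag{1.5}$$
Fix a cutoff $\chi_0(r)$, supported near $L$ and equal to $1$ near $r=0$. For noninteger $0<\mu<2$, we write $u\in\mathcal C^\mu$ if $u=\chi_0P+u'$, where $u'\in\mathcal A^\mu$ and $P$ is a polynomial in $\eta$ of degree less than $\mu$ whose coefficients depend on $(t,s)$. The $k$-th norm of $u$ is that of $u'$ plus the $C^k$ norms of these coefficients. For $\mu<0$ we put $\mathcal C^\mu=\mathcal A^\mu$.

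A function is *of class $k$* if its $k$-th norm is finite. Functions on a face are identified with functions on $\Omega$ that are independent of $z$. For $0<\varepsilon<1$, an element of $\mathcal C^{1+\varepsilon}$ of class $\infty$ is smooth away from $L$, and it is $C^{1,\varepsilon}$ up to $L$ together with all its time derivatives.

Let $x(t,y)$ be the flow, $J=\det(\partial x/\partial y)$ and $U=(x,h)$. With $d$ the exterior derivative in $y$, the problem becomes $\Phi(U)=0$, where
$$\begin{aligned}\Phi_1&=x_{tt}\cdot dx+d\big(h+\phi(t,x)\big),&\Phi_2&=\log J+e(h)-\kappa_0,\\ \Phi_S&=h|_S,&\Phi_B&=b(t,x)|_B .\end{aligned} \tag{1.6}$$
The data are $x_0=x|_{t=0}$, $v_0=x_t|_{t=0}$ and $\kappa_0=\log(\rho J)|_{t=0}$. We take $U$ in the space $X$ of functions with components in $\mathcal C^{1+\varepsilon}$. Then $\Phi(U)$ lies in the space $Y$ of quadruples $f$ with
$$f_1,\ df_1,\ f_2\in\mathcal C^\varepsilon,\qquad f_S,\ f_B\in\mathcal C^{1+\varepsilon}.$$
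Indeed $d\Phi_1=dx_{tt}\wedge dx$ contains only first derivatives in $y$.

As in [L1], compatibility means solvability by power series in $t$. The data are *compatible of order $K$* if they are attained by some $U^0\in X$ of class $K$ on an interval $[0,T_0]$ such that
$$\|\Phi(U^0)\|_{Y,0}\le\Lambda t^K\quad\text{on each }[0,t]\subset[0,T_0]. \tag{1.7}$$
For $K=\infty$ we ask for one $U^0$ that satisfies this for every finite $K$.

**Theorem 1.1.** *For each $0<\varepsilon<1$ there is a $K_0$ with the following property. Let $x_0$ be an embedding with $J>0$ and with $b(0,x_0)>0$ off $B$, and let $\kappa_0\in\mathcal C^\varepsilon$ be of class $\infty$. Suppose that the data are compatible of order $K$, where $K_0\le K\le\infty$. Suppose also that (1.3) holds at $t=0$ and that $(2+\varepsilon)\omega<\pi$ along the initial shoreline.*

*Then, for some $T>0$, the problem (1.1)–(1.3) has a solution $U\in X$ on $[0,T]$ of class $\lfloor K/4\rfloor$ with these data. It is the only solution of class $\lfloor K_0/4\rfloor$. On sets of data that satisfy the hypotheses uniformly with $K=K_0$, the time $T$ is uniform and the solution depends continuously on the data in $C^1$.*

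The vorticity is arbitrary, and both the shoreline and the contact angle move. In the following cases the hypotheses become explicit.

**Theorem 1.2.**

*(a) Let $e'>0$. Suppose that the data are smooth on $\Omega$, with $x_0$ as in Theorem 1.1, and that the formal power series solution of $\Phi_1=\Phi_2=0$ satisfies $\Phi_S=\Phi_B=0$. If (1.3) holds initially and $\omega<\pi/2$, then there is a unique local solution of class $\infty$.*

*(b) Let $e\equiv0$. There is an absolute constant $\omega_0>0$ such that no higher compatibility condition is needed when $\omega<\omega_0$. That is, let $x_0$ be smooth and as in Theorem 1.1, with $x_0(B)$ on the bed. Let $v_0$ be smooth, with $\operatorname{div}v_0=0$ and $b_t+v_0\cdot\nabla b=0$ on $\mathcal B_0$. If (1.3) holds initially, then Theorem 1.1 applies.*

*(c) In either case, consider a lake at rest under gravity $g$, with smooth depth $H(x')$ vanishing simply on the shore. Let*
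$$b=x^3+H(x')+\beta b_1(t,x),\qquad\phi=gx^3+\beta\phi_1(t,x),$$
*where $b_1,\phi_1$ are smooth and vanish for $t\le0$. For every $\beta$ there is a unique local solution of class $\infty$. It exists on any prescribed finite time interval if $\beta$ is small enough.*

Part (b) gives existence in the small-angle regime of [dP]. Part (c) covers waves generated by tides or by a moving sea floor, on beaches of any slope.

There are some limits. We do not optimize $K_0$ or $\omega_0$. For an incompressible liquid with a large acute angle, compatibility is a real and nonlocal restriction on the data. It is, however, preserved by the evolution, since a solution of class $\infty$ serves as its own $U^0$ at later times.

The proof rests on three observations.

First, the energy estimates need no elliptic theory. Lindblad's modified Lie derivatives [L1] commute with both the gradient and the divergence. This remains true for vector fields tangent to both faces of a corner. Every commutator can then be controlled by trading a tangential derivative for a time derivative.

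Second, let $\xi$ be the displacement and $\sigma$ the good unknown of Alinhac [Al]. The linearized condition on the surface is $\sigma=aN\cdot\xi$. Read as a Dirichlet condition for $\sigma$, it leads to a mixed problem with singular exponent $\pi/(2\omega)$. We read it as a condition on the normal component of $\xi$. The first exponent for $\xi$ is then $\pi/\omega-1$, which exceeds $1$ exactly for acute angles. The use of time derivatives and Neumann problems at a corner appears in two dimensions in [MW, LMi]. The analysis of the sector is Kondrat'ev's [Ko].

Third, $N$ is one derivative rougher at $L$ than $\xi$ has to be. For an exact solution this causes no loss, because $aN=x_{tt}+\nabla\phi$ is as regular as $x$. For an iterate, $x_{tt}+\nabla\phi$ is slightly oblique, and the energy estimate fails for the oblique condition. We solve with the true normal, and then remove the resulting singularity by a correction whose size is quadratic. This gives an approximate inverse in the sense of Zehnder [Z], which suffices for a Nash–Moser iteration.

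## 2. The function spaces and the linearized equation

In Sections 2–6 all functions are of class $\infty$ and are defined for $0\le t\le T\le T_0$.

Near $L$ we have $dy\sim r^2\,(dr/r)\,dz\,ds$. Thus $r^{-\mu}\mathcal A^\mu$ is an ordinary Sobolev scale on a manifold with a cylindrical end, and
$$|Z^\alpha u|\le Cr^\mu\|u\|_{\mathcal A^\mu,|\alpha|+2}.$$
The following facts are immediate from this bound and Leibniz' rule, each with a fixed loss in $k$. The spaces decrease as $\mu$ increases. The derivatives $\partial_y$ map $\mathcal C^\mu$ to $\mathcal C^{\mu-1}$, while $\partial_t$ and $\partial_s$ preserve $\mathcal C^\mu$. For $\mu>0$, the space $\mathcal C^\mu$ is an algebra closed under composition with smooth functions. Also
$$\mathcal C^\varepsilon\cdot\mathcal C^\mu\subset\mathcal C^{\min(\mu,\varepsilon)},\qquad\mathcal A^\nu\cdot\mathcal C^\mu\subset\mathcal A^{\nu+\min(\mu,0)}. \tag{2.1}$$

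For noninteger $-1<\mu<2$ we have
$$u\in\mathcal A^{-1},\quad\partial_\eta u\in\mathcal C^{\mu-1}\quad\Longrightarrow\quad u\in\mathcal C^\mu. \tag{2.2}$$
To see this, subtract a linear function if $\mu>1$, so that $r\partial_ru,\partial_zu\in\mathcal A^\mu$. If $\mu<0$, integrate in $r$ from a fixed positive value and use Hardy's inequality. If $\mu>0$, integrate from $r=0$. The limit at $r=0$ does not depend on $z$, because $\partial_zu\to0$.

Let $A=x_{tt}+\nabla\phi(t,x)$. For a variation $(\xi,h')$ of $U$ put $\sigma=h'+A\cdot\xi$, and define
$$\zeta[\xi]=\xi\cdot dx-2\int_0^t\xi\cdot dx_t\,dt'.$$
Then $\partial_t^2\zeta[\xi]=\xi_{tt}\cdot dx-\xi\cdot dx_{tt}$. Writing $\operatorname{div}_x$ for the Eulerian divergence, the components of $\Phi'(U)(\xi,h')$ are
$$\partial_t^2\zeta[\xi]+d\sigma,\qquad\operatorname{div}_x\xi+e'(h)(\sigma-A\cdot\xi),\qquad(\sigma-A_S\cdot\xi)|_S,\qquad A_B\cdot\xi|_B, \tag{2.3}$$
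where $A_S=A|_S$ and $A_B=\nabla b(t,x)|_B$ belong to $\mathcal C^{1+\varepsilon}$.

For $F\in\{S,B\}$, let $N_F\in\mathcal C^\varepsilon$ be the outer unit normal of $x(t,F)$. Decompose
$$A_F=a_FN_F+\tau_F,\qquad\tau_F\perp N_F.$$
Since $\Phi_1=A\cdot dx+dh$, we have
$$\tau_S\cdot dx=\Phi_1-d\Phi_S\ \text{ on }TS,\qquad\tau_B\cdot dx=d\Phi_B\ \text{ on }TB. \tag{2.4}$$
For a solution, $\tau_F=0$ and $a_S=a$. We call $U$ *admissible*, with constant $c>0$, if
$$J\ge c,\qquad a_S\ge c,\qquad|a_B|\ge c,\qquad c\le\omega\le\frac{\pi}{2+\varepsilon}-c.$$

Through Section 6 we assume that $U$ is admissible and that, for some $\lambda\ge1$,
$$\|U\|_{X,k}\le C_k\lambda^{\max(k-10,0)}\qquad\text{for all }k. \tag{2.5}$$
We say that $u$ has *size $\delta$* in a given space if
$$\|u\|_k\le C_k'\,\delta\,\lambda^{k+C}\qquad\text{for all }k.$$
Here $C$ depends only on $\varepsilon$. Each $C'_k$ depends on $c,T_0,b,\phi,e$ and finitely many of the constants in the hypotheses, but not on $\lambda$, $\delta$ or $T$. Operations with a fixed loss of derivatives preserve size, and sizes multiply under products.

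A *coefficient* is a smooth function of $t,y,U,\partial_yx$ and their first two time derivatives, or the restriction of such a function to a face or to $L$. By (2.5), a coefficient $q$ lies in $\mathcal C^\varepsilon$ and satisfies
$$|Z^\alpha q|\le C_\alpha\lambda^{\max(|\alpha|-1,0)}. \tag{2.6}$$

The symbol $\mathcal V$ denotes any Volterra operator $\mathcal Vu=\int_0^tk(t,t')u(t')\,dt'$ whose matrix kernel obeys such bounds. If $q$ is uniformly invertible, then $(q+\mathcal V)^{-1}$ has the form $q^{-1}+\mathcal V$, by the Neumann series. Differentiating the equation and using Gronwall's lemma shows that this inverse preserves size.

All unknowns and sources in Sections 3–6 vanish for $t\le t_0$, for some $t_0>0$. Every construction preserves this property.

## 3. Existence and energy estimates for the linear problem

We first replace $A_F$ by its normal part, and consider
$$\partial_t^2\zeta[\xi]+d\sigma=f_1,\qquad\operatorname{div}_x\xi+e'(h)(\sigma-A\cdot\xi)=f_2, \tag{3.1}$$
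$$\sigma=a_SN_S\cdot\xi\ \text{ on }S,\qquad N_B\cdot\xi=0\ \text{ on }B. \tag{3.2}$$

**Proposition 3.1.** *If $f_1,df_1,f_2$ have size $\delta$ in $\mathcal C^\varepsilon$, then (3.1)–(3.2) has a unique solution with $\xi,\sigma,d\sigma\in\mathcal A^{-1}$. These have size $\delta$.*

*Proof.* **The weak form.** Put $W=J(\partial x/\partial y)^{-1}\xi$, so that $\operatorname{div}_x\xi=J^{-1}\operatorname{div}W$. Let $n$ be the Euclidean outer normal of $\Omega$. Then (3.2) says that $\sigma=\alpha W\cdot n$ on $S$ and $W\cdot n=0$ on $B$, where $\alpha$ is a positive coefficient.

Subtract from $W$ the field $(0,0,\int_0^{y^3}Jf_2\,dy^3)$, which has divergence $Jf_2$ and no flux through $B$. With $\gamma=Je'(h)$, set
$$m(\sigma,\vartheta)=\int_\Omega\gamma\sigma\vartheta\,dy+\int_S\alpha^{-1}\sigma\vartheta\,dS .$$
The problem becomes
$$GW_{tt}+B_1W_t+B_0W+d\sigma=F_1, \tag{3.3}$$
$$\int_\Omega W\cdot d\vartheta\,dy=m(\sigma+F_2,\vartheta)+\int_\Omega\gamma\,(B_2\cdot W)\,\vartheta\,dy\qquad\text{for all }\vartheta\in H^1(\Omega). \tag{3.4}$$
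Here $G=J^{-1}(\partial x/\partial y)^T(\partial x/\partial y)$ is positive definite and the $B_i$ are coefficients. The source $F_2$ is a pair of functions, one on $\Omega$ and one on $S$. Both $F_1$ and $F_2$ have size $\delta$ in the norms defined by $Z$ derivatives in $L^2$.

**The basic estimate.** Let
$$E(W,\sigma)=\int_\Omega\big(GW_t\cdot W_t+|W|^2\big)dy+m(\sigma,\sigma),\qquad|F|_m=m(F,F)^{1/2}.$$
Multiply (3.3) by $W_t$. Differentiate (3.4) in $t$ and then take $\vartheta=\sigma$. The terms $\int W_t\cdot d\sigma$ cancel. Since $\gamma$ is either zero or bounded below, we obtain
$$E'\le CE+CE^{1/2}\big(\|F_1\|_{L^2}+|F_2|_m+|\partial_tF_2|_m\big). \tag{3.5}$$
This proves uniqueness.

**Existence.** Restrict $\sigma$ and $\vartheta$ to the $j$-th member of an increasing sequence of finite-dimensional spaces with dense union in $H^1(\Omega)$. Add $j^{-1}\int\sigma\vartheta\,dy$ to the right side of (3.4). Then (3.4) gives $\sigma$ as a bounded affine function of $W$, and (3.3) becomes a linear ordinary differential equation in $L^2$.

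The estimate (3.5) applies to its solution and to all time derivatives, uniformly in $j$. Equation (3.3) then bounds $d\sigma$ in $L^2$. With the boundary term in $m$, this bounds $\sigma$ in $H^1$. A weak limit is a solution with $W\in C^\infty([0,T],L^2)$ and $\sigma\in C^\infty([0,T],H^1)$.

**Tangential derivatives.** Let $R$ be either the field $y^3(r-y^3)\partial_3$ or one of the fields $Z$ that come from $\Gamma$. These are smooth on $\Omega$ and tangent to both faces. Let $R$ act on $\sigma$ by differentiation, and on $W$ by the modified Lie derivative $[R,W]+(\operatorname{div}R)W$.

The flow of $R$ preserves $\Omega$, $S$ and $B$. The pairing $\int W\cdot d\vartheta\,dy$ is invariant when $\vartheta$ is pulled back as a function and $W$ as a vector density. Hence the pull-back of a solution solves a system of the form (3.3)–(3.4) with pulled-back coefficients. By (2.6), the difference quotients of these coefficients along the flow are bounded. So (3.5) bounds the difference quotients of $(W,\sigma)$ in terms of time derivatives that are already controlled.

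By induction on the number of fields $R$, the pair $(DW,D\sigma)$ exists for every word $D$ in $\partial_t$ and the fields $R$. It solves (3.3)–(3.4) with new sources. Apart from derivatives of the old sources, these consist of
$$(D_1q)\,D_2\partial_t^iW\ \ (i\le2)\ \text{ in }F_1,\qquad(D_1q)\,D_2\sigma\ \text{ and }\ (D_1q)\,D_2W\ \text{ in }F_2 .$$
Here $q$ is a coefficient, $|D_1|\ge1$ and $|D_1|+|D_2|\le|D|$.

Put $\mathcal E_k=\sum_{|D|\le k}\lambda^{-2|D|}E(DW,D\sigma)$. We have $|\partial_tD_2|\le|D|$, and $|D_1q|\le C\lambda^{|D_1|-1}$ by (2.6). So each of the terms above contributes at most $C\lambda^{|D|}\mathcal E_k^{1/2}$ to the bracket in (3.5). Therefore
$$\mathcal E_k'\le C_k\mathcal E_k+C_k\delta\lambda^C\mathcal E_k^{1/2},$$
and $\mathcal E_k^{1/2}\le C_k\delta\lambda^C$. Equation (3.3) gives corresponding $L^2$ bounds for the derivatives of $d\sigma$, and hence of $\sigma$. In particular the solution is smooth in the interior.

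**Derivatives in $z$.** By (3.1),
$$d\zeta[\xi]=d\xi\wedge dx-2\int_0^td\xi\wedge dx_t\,dt'=\int_0^t\!\!\int_0^{t'}df_1\,dt''dt'. \tag{3.6}$$
Let $Z'$ denote the fields $Z$ other than $\partial_z$. Then $r\,d\xi$ equals $\partial_z\xi\otimes(r\,dz)$ plus a combination of the $Z'\xi$, and the covector $r\,dz=dy^3-z\,dr$ never vanishes.

The symbol of the pair (divergence, curl) is injective. Hence $\partial_z\xi$ is a combination of $r\operatorname{div}_x\xi$, $r\,d\xi\wedge dx$ and the $Z'\xi$. Insert (3.1) and (3.6), and invert the Volterra operator acting on $\partial_z\xi$. This expresses $\partial_z\xi$ through $Z'\xi$, $\xi$, $\sigma$ and the sources, by operators of the form $q+\mathcal V$, where $q$ and the kernel may also depend smoothly on $z$. The first equation in (3.1) expresses $\partial_z\sigma=r\partial_3\sigma$ through $\xi_{tt}$, $\xi$ and $f_1$.

Induction on $l$ now gives, for all $\alpha$ and with $C$ fixed,
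$$\|\partial_z^lZ'^\alpha\xi\|_{L^2}\le C_{l,\alpha}\delta\lambda^{C+l+|\alpha|},\qquad\|\partial_z^lZ'^\alpha\sigma\|_{L^2}\le C_{l,\alpha}\delta\lambda^{C+l+|\alpha|+1}.$$
The bound for $d\sigma$ follows from (3.1). The solution is thus smooth up to the faces away from $L$, and (3.4) gives (3.2). ∎

## 4. The model problem in a sector

Let $Q=\{\eta^1,\eta^2>0\}$, with $r=\eta^1+\eta^2$ and $z=\eta^2/r$. Define $\mathcal A^\nu(Q)$ as in (1.5), with $0<r<\infty$ and with $(t,s)$ as parameters.

Let $\hat g(t,s)$ be a positive definite $2\times2$ matrix of coefficients, for which the opening of $Q$ is $\omega(t,s)$. In this section the kernels of the operators $\mathcal V$ do not depend on $\eta$. Write $\operatorname{curl}\zeta=\partial_1\zeta_2-\partial_2\zeta_1$ and $\nabla^\perp=(\partial_2,-\partial_1)$.

**Lemma 4.1.** *Let $|\nu|\le2+\varepsilon$, and let $F$ have size $\delta$ in $\mathcal A^{\nu-2}(Q)$. Then*
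$$\operatorname{curl}\big((\hat g+\mathcal V)\nabla^\perp\psi\big)=F,\qquad\psi|_{\partial Q}=0,$$
*has a unique solution in $\mathcal A^\nu(Q)$, and this has size $\delta$. If $F$ belongs to two of these spaces, the two solutions coincide.*

*Proof.* First omit $\mathcal V$ and fix $(t,s)$. The operator is $-(\det\hat g)\,\hat g^{ab}\partial_a\partial_b$. A linear change of variables turns it into a multiple of the Laplacian in a sector of opening $\omega$.

Expand in a sine series in the angle, and take the Mellin transform in the radius $\varrho$ on the line with real part $\nu$. Then $\varrho^2\Delta$ becomes multiplication by
$$(\nu+i\tau)^2-(j\pi/\omega)^2,\qquad\tau\in\mathbb R,\quad j\ge1 .$$
Since $\pi/\omega$ exceeds $2+\varepsilon$ uniformly, the modulus is at least a constant times $\tau^2+j^2$. By Plancherel's theorem, the operator is an isomorphism
$$\big\{r^{-\nu}\psi\in H^2(\tfrac{dr}{r}dz),\ \psi|_{z=0,1}=0\big\}\longrightarrow\big\{r^{2-\nu}F\in L^2(\tfrac{dr}{r}dz)\big\},$$
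with uniformly bounded inverse. The multiplier has no zeros between the lines in question, so the inverses for different $\nu$ agree.

The term with $\mathcal V$ is a Volterra operator that is bounded between the same spaces. The Neumann series therefore converges for each $\nu$, and agreement of the inverses is preserved.

Now take difference quotients in $t$, $s$ and $\log r$ in the original variables, where $Q$ is fixed. A derivative $Z'^\alpha\psi$ solves the same problem. Its source consists of derivatives of $F$ and of terms bounded by $C\lambda^{|\alpha|-|\beta|}$ times the above norm of $Z'^\beta\psi$, with $|\beta|<|\alpha|$. Induction gives the bounds for these derivatives. Finally, $\partial_z^2\psi$ enters the equation through an invertible operator $q+\mathcal V$. Solving for it and differentiating gives the remaining bounds. ∎

Consider now the system for $w=(w^1,w^2)$:
$$\partial_1w^1+\partial_2w^2=F,\qquad\operatorname{curl}\big((\hat g+\mathcal V)w\big)=F',\qquad w^1|_{\eta^1=0}=F_S,\qquad w^2|_{\eta^2=0}=F_B. \tag{4.1}$$

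**Lemma 4.2.** *Let $-1<\nu\le1+\varepsilon$.*

*(a) If $F,F'\in\mathcal A^{\nu-1}(Q)$ and $F_S,F_B\in\mathcal A^\nu(Q)$, then (4.1) has a solution in $\mathcal A^\nu(Q)$.*

*(b) Let $\nu$ be a noninteger, and let $w\in\mathcal A^{-1}$ be a solution supported in the support of $\chi_0$. If $F,F'\in\mathcal C^{\nu-1}$ and $F_S,F_B\in\mathcal C^\nu$, then $w\in\mathcal C^\nu$.*

*In both cases size is preserved.*

*Proof.* Write
$$w^1d\eta^2-w^2d\eta^1=\varpi_r\,dr+\varpi_z\,dz,\qquad\varpi_r=zw^1-(1-z)w^2,\qquad\varpi_z=r(w^1+w^2).$$
The divergence equation and the boundary conditions become
$$\partial_r\varpi_z-\partial_z\varpi_r=rF,\qquad\varpi_r|_{z=1}=F_S,\qquad\varpi_r|_{z=0}=-F_B. \tag{4.2}$$

(a) A particular solution of (4.2) is
$$\varpi_z^\flat=\int_0^r\Big(F_S+F_B+r'\!\int_0^1F\,dz\Big)dr',\qquad\varpi_r^\flat=-F_B+z\,\partial_r\varpi_z^\flat-r\int_0^zF\,dz'.$$
Since $\nu>-1$, Hardy's inequality shows that the corresponding field $w^\flat$ lies in $\mathcal A^\nu(Q)$. Set $w=w^\flat+\nabla^\perp\psi$, and find $\psi\in\mathcal A^{\nu+1}(Q)$ by Lemma 4.1.

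(b) We first remove the polynomial parts of the data. If $0<\nu<1$, subtract $\chi_0$ times the constant field $(F_S,F_B)|_{r=0}$. If $\nu>1$, let $F^0$, $F_S^0+F_S^1r$ and $F_B^0+F_B^1r$ be the polynomial parts, and subtract $\chi_0$ times
$$\big(F_S^0+F_S^1\eta^2+F^0\eta^1,\ F_B^0+F_B^1\eta^1\big)+u(t,s)\,(\eta^1,-\eta^2).$$
The last term does not affect the divergence or the boundary values. It contributes $(2\hat g_{12}+\mathcal V)u$ to the curl. Now $\hat g_{12}=(\hat g_{11}\hat g_{22})^{1/2}\cos\omega$ is bounded below, so $u$ can be chosen to remove the constant part of $F'$.

We may thus assume that the data are as in (a). By (4.2), the flux $\int_0^1\varpi_z\,dz$ differs from $\varpi_z^\flat$ by a function independent of $r$. The flux is square integrable for $dr/r$, because $w\in\mathcal A^{-1}$, and $\varpi_z^\flat\to0$ as $r\to0$. So the two are equal, and $w^\flat$ has bounded support.

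It follows that $w-w^\flat=\nabla^\perp\psi$, where $\psi=\int_0^z(\varpi_z-\varpi_z^\flat)\,dz'$ lies in $\mathcal A^0(Q)$ and vanishes on $\partial Q$. This $\psi$ solves the problem of Lemma 4.1, with a source in both $\mathcal A^{-2}(Q)$ and $\mathcal A^{\nu-1}(Q)$. Hence $\psi\in\mathcal A^{\nu+1}(Q)$. ∎

## 5. Regularity at the shoreline

We freeze the coefficients on $L$. Let $M(t,s)$ be the matrix with columns $M_1,M_2,M_s$, the values on $L$ of $\partial_{\eta^1}x,\partial_{\eta^2}x,\partial_sx$. Given $\xi$, put
$$M^{-1}\xi=(w^1,w^2,w^s),\qquad w=(w^1,w^2),\qquad\zeta^0_i=\xi\cdot M_i-2\int_0^t\xi\cdot\partial_tM_i\,dt' .$$
Then $\zeta^0=(g+\mathcal V)M^{-1}\xi$ with $g=M^TM$. Solving the $s$ component for $w^s$ gives
$$w^s=(q+\mathcal V)w+(q+\mathcal V)\zeta_s^0,\qquad(\zeta_1^0,\zeta_2^0)=(\hat g+\mathcal V)w+(q+\mathcal V)\zeta_s^0. \tag{5.1}$$
Here the various $q$ and $\mathcal V$ are independent of $\eta$, and $\hat g_{ab}=g_{ab}-g_{as}g_{bs}/g_{ss}$. This is the Euclidean metric on the plane orthogonal to the shoreline, so the opening of $Q$ is the contact angle.

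Let $P_S,P_B$ be vector coefficients on the two faces whose values on $L$ are multiples of $N_S,N_B$ by factors bounded away from zero. Then $P_S|_L\cdot\xi$ is a nonzero multiple of $w^1$, and $P_B|_L\cdot\xi$ is a nonzero multiple of $w^2$.

**Proposition 5.1.** *Let $\mu>-1$ be a noninteger. Suppose either that $\mu\le\varepsilon$, or that $\mu\le1+\varepsilon$ and $P_S,P_B$ have size $1$ in $\mathcal C^{1+\varepsilon}$. Suppose that*
$$\xi\in\mathcal A^{-1},\qquad\operatorname{div}_x\xi,\ d\zeta[\xi]\in\mathcal C^{\mu-1},\qquad P_F\cdot\xi|_F\in\mathcal C^\mu\quad(F=S,B),$$
*all of size $\delta$. Then $\xi$ has size $\delta$ in $\mathcal C^\mu$.*

*Proof.* Suppose that $\xi\in\mathcal C^\nu$, where $\nu=-1$ or $\nu>-1$ is a noninteger. Let $\nu<\nu'\le\min(\nu+\varepsilon,\mu)$, with $\nu'$ a noninteger. We show that $\xi\in\mathcal C^{\nu'}$. A number of such steps depending only on $\varepsilon$ proves the proposition.

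Near $L$, the quantities
$$\partial_1w^1+\partial_2w^2,\qquad\partial_1\zeta_2^0-\partial_2\zeta_1^0,\qquad\partial_1\zeta_s^0,\qquad\partial_2\zeta_s^0 \tag{5.2}$$
differ from $\operatorname{div}_x\xi$ and the components of $d\zeta[\xi]$ by terms of two kinds, and by time integrals of such terms.

- The first kind is $\partial_\eta\xi$ times a coefficient minus its value on $L$. It lies in $\mathcal A^\varepsilon\cdot\mathcal C^{\nu-1}$.
- The second kind is $\partial_s\xi$ times a coefficient. It lies in $\mathcal C^\varepsilon\cdot\mathcal C^\nu$.

By (2.1), both kinds lie in $\mathcal C^{\nu'-1}$. Hence so do the quantities (5.2). In particular $\zeta_s^0\in\mathcal C^{\nu'}$, by (2.2).

On the faces, freezing $P_F$ produces the error $(P_F-P_F|_L)\cdot\xi$. If $\mu\le\varepsilon$, it lies in $\mathcal A^{\varepsilon+\min(\nu,0)}\subset\mathcal C^{\nu'}$. In the other case $P_F-P_F|_L$ is $r$ times a function on $L$, plus an element of $\mathcal A^{1+\varepsilon}$. The error then lies in $\mathcal C^{\nu'}$ again.

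By (5.1), $\chi_0w$ therefore solves (4.1) with data as in Lemma 4.2(b), for the exponent $\nu'$. The terms produced by the cutoff vanish near $L$ and belong to all the spaces. Thus $\chi_0w\in\mathcal C^{\nu'}$. The same follows for $w^s$ by (5.1), and hence for $\xi$. ∎

The next result supplies the correction described in the introduction.

**Proposition 5.2.** *Let $F_S,F_B$ have size $\delta$ in $\mathcal A^\varepsilon$. There are $\xi\in\mathcal A^\varepsilon$ and $\Pi\in\mathcal A^{1+\varepsilon}$ such that*
$$\zeta[\xi]+d\Pi=0,\qquad\operatorname{div}_x\xi\in\mathcal A^\varepsilon,\qquad P_F\cdot\xi|_F-F_F\in\mathcal A^{1+\varepsilon}\quad(F=S,B).$$
*All these quantities have size $\delta$ in the spaces indicated.*

*Proof.* For any $\Pi$, the equation $\zeta[\xi]=-d\Pi$ is a Volterra equation. Call its solution $\xi[\Pi]$.

Let $\varepsilon\le\nu<1+\varepsilon$, and suppose that we are given $F_0\in\mathcal A^{\nu-1}$ and $F_S,F_B\in\mathcal A^\nu$. We claim that there is a $\Pi\in\mathcal A^{\nu+1}$ with
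$$\operatorname{div}_x\xi[\Pi]-F_0\in\mathcal A^{\nu+\varepsilon-1},\qquad P_F\cdot\xi[\Pi]-F_F\in\mathcal A^{\nu+\varepsilon}. \tag{5.3}$$

Multiply the data by $\chi_0$, and divide $F_S,F_B$ by the nonzero factors mentioned before Proposition 5.1. Solve (4.1) with these data and $F'=0$, by Lemma 4.2(a). Define $w^s$ by (5.1) with $\zeta_s^0=0$, and put $\xi^0=M(w^1,w^2,w^s)$.

The form $\zeta_1^0d\eta^1+\zeta_2^0d\eta^2$ is closed in $\eta$ and lies in $\mathcal A^\nu(Q)$. Integrating from $r=0$, we write it as $-d_\eta\Pi^0$ with $\Pi^0\in\mathcal A^{\nu+1}(Q)$. Let $\Pi=\chi_0\Pi^0$.

We have $\partial_s\Pi\in\mathcal A^{\nu+1}$. Also, $\partial x$ and $\partial x_t$ differ from $M$ and $\partial_tM$ by elements of $\mathcal A^\varepsilon$. Hence $\zeta[\chi_0\xi^0]+d\Pi\in\mathcal A^{\nu+\varepsilon}$, and so $\xi[\Pi]-\chi_0\xi^0\in\mathcal A^{\nu+\varepsilon}$. Freezing coefficients as in the previous proof gives (5.3).

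Apply the claim first with $\nu=\varepsilon$ and $F_0=0$. Then apply it to the remaining errors with $\nu=2\varepsilon,3\varepsilon,\dots$, until $\nu+\varepsilon\ge1+\varepsilon$. The sum of the functions $\Pi$ has the required properties. ∎

## 6. An approximate inverse of the linearized operator

**Proposition 6.1.** *Let $U$ be admissible and satisfy (2.5). Suppose that $\Phi(U)$ has size $\delta'\le1$ in $Y$. Let $f$ have size $\delta$ in $Y$ and vanish for $t\le t_0$. Then there is a $u$ of size $\delta$ in $X$, vanishing for $t\le t_0$, such that*
$$\Phi'(U)u-f\quad\text{has size }\delta\delta'\text{ in }Y.$$

*Proof.* Subtracting the variation $(\xi,h')=(f_BA_B/|A_B|^2,\,f_S)\in X$, we may assume that $f_S=f_B=0$.

**Step 1: the problem with normal boundary conditions.** Let $(\xi_0,\sigma_0)$ be given by Proposition 3.1. By (3.6), $d\zeta[\xi_0]\in\mathcal C^\varepsilon$. We apply Proposition 5.1 twice, with $P_F=a_FN_F$.

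Since $d\sigma_0\in\mathcal A^{-1}$, (2.2) gives $\sigma_0\in\mathcal A^{\varepsilon-1}$. Also $\operatorname{div}_x\xi_0\in\mathcal A^{-1}$ by (3.1). Proposition 5.1 with $\mu=\varepsilon-1$ gives $\xi_0\in\mathcal A^{\varepsilon-1}$.

Now (3.1) shows that $d\sigma_0$ and $\operatorname{div}_x\xi_0$ lie in $\mathcal A^{\varepsilon-1}$, so $\sigma_0\in\mathcal C^\varepsilon$. Proposition 5.1 with $\mu=\varepsilon$ gives $\xi_0\in\mathcal C^\varepsilon$. Using (3.1) and (2.2) once more, we conclude that
$$\xi_0\in\mathcal C^\varepsilon,\qquad\operatorname{div}_x\xi_0\in\mathcal C^\varepsilon,\qquad\sigma_0\in\mathcal C^{1+\varepsilon},$$
all of size $\delta$.

**Step 2: the correction.** By (2.4), $\tau_F$ has size $\delta'$ in $\mathcal C^\varepsilon$. Let $\tau_F^0=\chi_0\,\tau_F|_L$, and from now on put
$$P_F=A_F-\tau_F^0=a_FN_F+(\tau_F-\tau_F^0).$$
Then $P_F\in\mathcal C^{1+\varepsilon}$, and $P_F$ equals $a_FN_F$ on $L$. The function $(\tau_F-\tau_F^0)\cdot\xi_0$ has size $\delta\delta'$ in $\mathcal A^\varepsilon$.

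Proposition 5.2 provides $\xi_1\in\mathcal A^\varepsilon$ and $\Pi\in\mathcal A^{1+\varepsilon}$ with $\zeta[\xi_1]+d\Pi=0$, with $\operatorname{div}_x\xi_1\in\mathcal A^\varepsilon$, and with
$$R_F:=P_F\cdot\xi_1+(\tau_F-\tau_F^0)\cdot\xi_0\in\mathcal A^{1+\varepsilon}.$$
All of these have size $\delta\delta'$.

**Step 3: the sum is regular.** Put $\xi=\xi_0+\xi_1$ and $\sigma=\sigma_0+\Pi_{tt}$. Then $d\zeta[\xi]=d\zeta[\xi_0]$ and $\operatorname{div}_x\xi$ lie in $\mathcal C^\varepsilon$. By (3.2),
$$P_S\cdot\xi=\sigma_0+R_S\ \text{ on }S,\qquad P_B\cdot\xi=R_B\ \text{ on }B,$$
and both lie in $\mathcal C^{1+\varepsilon}$. Proposition 5.1 with $\mu=1+\varepsilon$ shows that $\xi$ has size $\delta$ in $\mathcal C^{1+\varepsilon}$. Hence $u=(\xi,\sigma-A\cdot\xi)$ has size $\delta$ in $X$.

By (2.3), the four components of $\Phi'(U)u-f$ are
$$0,\qquad\operatorname{div}_x\xi_1+e'(h)(\Pi_{tt}-A\cdot\xi_1),\qquad\Pi_{tt}-R_S-\tau_S^0\cdot\xi,\qquad R_B+\tau_B^0\cdot\xi .$$
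They have size $\delta\delta'$ in $Y$. ∎

## 7. The proof of the theorems

The space $X$ has smoothing operators $S_\lambda$ such that, for $j\le k$,
$$\|S_\lambda u\|_k\le C_k\lambda^{k-j}\|u\|_j,\qquad\|u-S_\lambda u\|_j\le C_k\lambda^{j-k}\|u\|_k. \tag{7.1}$$
To construct them, write $u=\chi_0P+u'$. Extend the coefficients of $P$ and the function $r^{-1-\varepsilon}u'$ across the ends of the intervals in $t$ and $z$ by Seeley's operator. Then mollify in the variables $(t,s,\log r,z)$ near $L$, and in ordinary coordinates elsewhere, using a kernel whose moments of positive order vanish.

We apply $S_\lambda$ only to $U^0$, which is given on $[0,T_0]$, and to functions that extend by zero to $t<0$. The constants are therefore independent of $T$. The usual interpolation inequalities hold in $X$ and $Y$. On an interval of length at least $1/\lambda$ they give, for $\delta\le1$,
$$\|f\|_0\le\delta,\quad\|f\|_k\le C_k\lambda^k\ \text{ for all }k\quad\Longrightarrow\quad f\text{ has size }\delta^{9/10}. \tag{7.2}$$

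Fix an integer $k_*\ge10$, to be specified in the proof of uniqueness.

**Proposition 7.1.** *There is a $K_0$, depending only on $\varepsilon$, with the following property. Given $\Lambda,c,T_0$, there is a $\lambda_*$ such that the following holds for $T\le T_0$ and $\lambda_0\ge\max(\lambda_*,1/T)$. Suppose that $\|U^0\|_{K_0}\le\Lambda$ on $[0,T_0]$, that $U^0$ is admissible on $[0,T]$, and that*
$$\|\Phi(U^0)\|_0\le\Lambda\min(t,\lambda_0^{-1})^{K_0}\quad\text{on each }[0,t]\subset[0,T]. \tag{7.3}$$
*Then $\Phi(U)=0$ has a solution on $[0,T]$ with the same data as $U^0$, and $\|U-U^0\|_{k_*}\le C\lambda_0^{-1}$. If $U^0$ is of class $K\ge K_0$ and satisfies (1.7), then $U$ is of class $\lfloor K/4\rfloor$.*

*Proof.* Let $\lambda_{n+1}=\lambda_n^{3/2}$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We construct
$$U_n=S_{\lambda_n}U^0+\sum_{j<n}w_j,\qquad w_j=\chi(2\lambda_jt)\,S_{\lambda_{j+1}}u_j,$$
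where $u_j$ vanishes for $t\le1/\lambda_j$. For an exponent $N$ chosen below, the induction hypothesis is
$$\delta_n:=\|\Phi(U_n)\|_0\le\lambda_n^{-N},\qquad\|u_j\|_0\le\lambda_{j+1}^{-k_*-1}\quad(j<n). \tag{7.4}$$

By (7.1), $\|w_j\|_k\le C_k\lambda_{j+1}^{k-k_*-1}$. Thus $\|U_n-U^0\|_{k_*}\le C\lambda_0^{-1}$, and $U_n$ is admissible with constant $c/2$. It also satisfies (2.5) with $\lambda=\lambda_n$ and with constants independent of $n$ and $\lambda_0$. Consequently $\|\Phi(U_n)\|_k\le C_k\lambda_n^k$, and $\Phi(U_n)$ has size $\delta_n^{9/10}$ by (7.2).

Define $u_n$ by Proposition 6.1, with $f_n=-\chi(\lambda_nt)\Phi(U_n)$. Then $\Phi(U_{n+1})$ is the sum of the following five terms.

1. The term $(1-\chi(\lambda_nt))\Phi(U_n)$. It is supported in $t\le2/\lambda_n$, where all $w_j$ with $j<n$ vanish. By (7.1) and (7.3), its norm is $O(\lambda_n^{C-K_0})$.
2. The term $\Phi'(U_n)u_n-f_n$. Its norm is $O(\lambda_n^C\delta_n^{9/5})$ by Proposition 6.1.
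3. The term $\Phi'(U_n)(w_n-u_n)$. We have $w_n-u_n=\chi(2\lambda_nt)(S_{\lambda_{n+1}}-1)u_n$, so its norm is $O(\lambda_n^C(\lambda_n/\lambda_{n+1})^k)$ for every $k$.
4. The term $\Phi'(U_n)(S_{\lambda_{n+1}}-S_{\lambda_n})U^0$. Its norm is $O(\lambda_n^{C-K_0})$.
5. The Taylor remainder. Its norm is $O(\|U_{n+1}-U_n\|_{10}^2)$, which is $O(\lambda_n^C\delta_n^{9/5}+\lambda_n^{C-K_0})$.

Hence there is a $C_1$, depending only on $\varepsilon$, such that for every $k$
$$\delta_{n+1}\le C\lambda_n^{C_1}\big(\delta_n^{9/5}+\lambda_n^{-K_0}\big)+C_k\lambda_n^{-k},\qquad\|u_n\|_0\le C\lambda_n^{C_1}\delta_n^{9/10}. \tag{7.5}$$
Choose $N$ so that
$$\tfrac3{10}N>C_1+2,\qquad\tfrac9{10}N>C_1+\tfrac32(k_*+1)+1 .$$
Only finitely many norms of $\kappa_0$ enter (7.5) with $k=2N$. Choose $K_0\ge20(N+C_1+k_*)$ so large that these norms are controlled by $\|U^0\|_{K_0}$. If $\lambda_*$ is large, then (7.4) holds for $n=0$, and (7.5) propagates it.

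The sequence therefore converges in class $k_*$ to a solution. Each $w_j$ vanishes near $t=0$, so the data are those of $U^0$.

Finally, suppose that $U^0$ is of class $K<\infty$ and satisfies (1.7). Then (7.5) holds with $K$ in place of $K_0$, and with a new constant. For large $n$, a bound $\delta_n\le\lambda_n^{-N'}$ with $N'\ge N$ then gives $\delta_{n+1}\le\lambda_{n+1}^{-N''}$, where $N''=\min(N'+\tfrac12,K/2)$. So eventually $\delta_n\le\lambda_n^{-K/2}$, and
$$\|w_n\|_k\le C_k\lambda_n^{3k/2+C_1-9K/20}.$$
This is summable for $k\le K/4$. The case $K=\infty$ follows. ∎

*Proof of Theorem 1.1.* **Existence.** Since $\Phi(U^0)$ vanishes at $t=0$, we have $a_S=a$ and $|a_B|=|\nabla b|$ there. So $U^0$ is admissible for a short time. For small $T$, (1.7) gives (7.3) with $\lambda_0=1/T$, and Proposition 7.1 provides a solution.

For small $T$, the map $x(t,\cdot)$ is $C^1$ close to $x_0$, so it is an embedding. The quotient $b(t,x)/y^3$ stays positive, so the liquid touches the bed only along $x(t,B)$. Admissibility gives (1.3).

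**Uniqueness.** Let $\tilde U$ be a second solution of class $k_*$ with the same data, and put $u=\tilde U-U=(\xi,h')$. We first show that $u$ vanishes to high order at $t=0$.

Suppose that $\xi=t^{j+2}\xi_*+o(t^{j+2})$ and $h'=t^jh_*+o(t^j)$, as is true for $j=0$. The equation $\Phi_1=0$ gives
$$(j+2)(j+1)\xi_*=-\nabla h_*\quad\text{in }\mathcal D_0.$$
If $e'>0$, then $\Phi_2=0$ gives $h_*=0$. If $e\equiv0$, the remaining equations give $\operatorname{div}\xi_*=0$, $\xi_*\cdot N_B=0$ on $\mathcal B_0$, and $h_*=0$ on $\mathcal S_0$. Integration by parts again gives $h_*=0$. So $\xi_*=0$ in both cases. By induction, $u$ extends by zero to $t<0$ as a function of class $k_*-3$.

We have $\Phi'(U)u=f$, where $f$ is a quadratic Taylor remainder. Since $U$ is a solution, $\tau_F=0$. After subtracting the lift of $f_S,f_B$, the function $u$ is therefore the unique solution of (3.1)–(3.2), and the proof of Proposition 6.1 applies to it with no correction.

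Take $\lambda=1$ in that proof. The bound for $\|u\|_0$ uses only a fixed number of derivatives of $U$, $u$ and $f$. So there is a fixed $k_1$ such that, as long as $u$ remains small,
$$\|u\|_0\le C\|u\|_{k_1}^2\le C\|u\|_0^{3/2}\|u\|_{4k_1}^{1/2}\qquad\text{on }[0,t],$$
uniformly in $t$. We choose $k_*$ large enough for these estimates. The norm $\|u\|_0$ on $[0,t]$ is continuous in $t$ and vanishes at $t=0$. It must therefore vanish identically.

**Dependence on the data.** If the hypotheses hold uniformly, then $T$ and $\|U\|_{k_*}$ are uniform by Proposition 7.1. For a convergent sequence of such data, the solutions are precompact in $C^1$ by the Arzelà–Ascoli theorem. Every limit is a solution of class $k_*-1$ with the limiting data. Increasing $k_*$ by one, uniqueness shows that the whole sequence converges. ∎

*Proof of Theorem 1.2.* Functions that are smooth on $\Omega$ belong to $\mathcal C^{1+\varepsilon}$, by Taylor's formula. If $\omega<\pi/2$, then $(2+\varepsilon)\omega<\pi$ for some $\varepsilon>0$, by compactness.

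(a) The equation $\Phi_2=0$ gives $h$ in terms of $J$, and $\Phi_1=0$ then gives $x_{tt}$ in terms of space derivatives of $x$. So the formal series has smooth coefficients. By Borel's lemma it is the Taylor series of a smooth $U^0$, and $\Phi(U^0)$ vanishes to infinite order at $t=0$. Theorem 1.1 applies with $K=\infty$.

(b) Take $\varepsilon=1/2$. We use the following known regularity result for a bounded domain with two smooth faces meeting transversally (see [Da], and [dP] for the present geometry). If the opening is everywhere less than $\pi/(2m)$, then the variational solution of
$$\Delta u=f\in H^{m-1}(\mathcal D_0),\qquad u|_{\mathcal S_0}=0,\qquad\nabla_Nu|_{\mathcal B_0}\in H^{m-1/2}(\mathcal B_0)$$
belongs to $H^{m+1}(\mathcal D_0)$.

Insert $x_{tt}=-\nabla(h+\phi)$ into $\partial_t^2\Phi_2=0$ and $\partial_t^2\Phi_B=0$. This gives
$$\Delta(h+\phi)=-\operatorname{tr}(\nabla v)^2,\qquad h|_S=0,\qquad\nabla b\cdot\nabla(h+\phi)=b_{tt}+2v\cdot\nabla b_t+\nabla^2b(v,v)\ \text{ on }B.$$
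Apply $\partial_t^j$ at fixed $y$ and set $t=0$. The result is a mixed problem of the above type for $\partial_t^jh|_{t=0}$. Its data involve only time derivatives of $x$ of order at most $j+1$ and of $h$ of order less than $j$. The momentum equation then defines $\partial_t^{j+2}x|_{t=0}$.

Each step loses at most two derivatives. Fix $m$ large in terms of $K_0$, and put $\omega_0=\pi/(2m)$. The coefficients obtained for $j\le K_0$ then belong to $C^{K_0+3}(\Omega)$. Let $U^0$ be the resulting polynomial in $t$. By construction, $\Phi_1$, $\Phi_S$, $\partial_t^2\Phi_2$ and $\partial_t^2\Phi_B$ vanish to order $K_0$ at $t=0$. By the assumptions on $x_0$ and $v_0$, the functions $\Phi_2,\Phi_B$ and their first time derivatives vanish there too. Hence the data are compatible of order $K_0$.

(c) Take $r=H$, and let $U^0$ be the state of rest,
$$x=(y',\,y^3-r),\qquad h=g(r-y^3).$$
Its contact angle satisfies $\tan\omega=|\nabla H|$, so it is acute, and $a=g$. The only nonzero components of $\Phi(U^0)$ are $\beta\,d\phi_1$ and $\beta b_1|_B$. On $[0,t]$ they are bounded by $C_K|\beta|t^K$ for every $K$. Thus Theorem 1.1 applies with $K=\infty$.

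For a prescribed $T$, fix $\lambda_0$ large. If $\beta$ is small enough, then $U^0$ is admissible on $[0,T]$ and (7.3) holds. Proposition 7.1 gives the solution on the whole interval. It is $C^1$ close to the state of rest, so it is an embedding and satisfies (1.3) as before. ∎
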